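\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}
\title{\normalsize Cyclic covers of small branch degree that are not retract rational}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a cyclic cover of $\P^n_\C$, $n\geq 15$, branched along a very general hypersurface of degree $d\geq 4$ is not retract rational, hence not stably rational. For covers of prime degree the same holds for $n=7$. In particular, a very general quartic double sevenfold is not stably rational. The proof specialises $R$-equivalence to quadric bundles over non-uniruled varieties.\\
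{\it Keywords}: stable rationality, $R$-equivalence, cyclic covers, quadratic forms.
\end{abstract}

\section{Introduction}

A variety is retract rational if the identity map of some dense open subset factors through an open subset of an affine space. Every stably rational variety has this property. Voisin \cite{V} proved by degeneration that a very general quartic double solid is not stably rational. Colliot-Th\'el\`ene and Pirutka \cite{CTP} treated cyclic covers of $\P^n_\C$, $n\geq3$, of prime degree and branch degree $d\geq n+1$, and Okada \cite{O} removed the primality assumption. Hassett, Pirutka and Tschinkel \cite{HPT} settled the quartic double fourfold. Schreieder \cite{S1,S2} replaced $n+1$ by a bound logarithmic in $n$; see also Moe \cite{Moe}.

For hypersurfaces, bounds independent of the dimension were found recently by Hotchkiss \cite{H} (degree $\geq5$) and by B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} (degree $\geq 4$). These results do not cover the quartic double spaces $y^2=f_4(x)$, which are the main case of this paper.

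\begin{defi}
Let $m\geq2$ divide $d$, and let $f$ be a form of degree $d$. The cyclic cover of $\P^n$ of degree $m$ branched along $f=0$ is the hypersurface $y^m=f(x_0,\ldots,x_n)$ in $\P(d/m,1,\ldots,1)$.
\end{defi}

Our result is the following (Theorem \ref{main}).

\begin{theo}
Let $X$ be a cyclic cover of $\P^n_\C$ of degree $m\geq 2$, branched along a very general hypersurface of degree $d\geq4$. Assume either that $n\geq15$, or that $n=7$ and $(m,d)\neq(4,4)$. Then $X$ is not retract rational. In particular, $X$ is not stably rational.
\end{theo}

In these dimensions the condition $d\geq n+1$ of \cite{CTP} thus becomes $d\geq4$. The covers with $d\leq 3$ are quadrics and cubics. One expects the theorem to hold for all $n\geq3$, but our constructions do not reach the quartic double spaces of dimension $5$, $6$ or $8\leq n\leq14$.

Following \cite{BBPZ}, we degenerate to a quartic singular along a nonlinear variety $Z$ and rescale the normal directions. This gives a quadric bundle over $Z$. The use of Pfister forms on such bundles goes back to Colliot-Th\'el\`ene and Ojanguren \cite{CTO} and to Schreieder \cite{S1}. For a double cover, the form that must be anisotropic is $\langle1\rangle\perp H$, where $H$ is the Hessian of the quartic along $Z$. We prove this anisotropy by a Noether--Lefschetz argument. We then fibre $Z$ over a non-uniruled variety, so that the rational curves to be controlled lie in one fibre. For $n=7$, the variety $Z$ is a cone over an elliptic sextic, and the invariant is the class on an Albert quadric studied by Kahn, Rost and Sujatha \cite{KRS}.

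From now on all fields contain $\C$, unless stated otherwise. We write $\pf{a_1,\ldots,a_r}=\bigotimes\langle1,a_i\rangle$, and refer to \cite{L} for standard facts on quadratic forms.

\section{$R$-equivalence on special fibres}

\begin{defi}
Let $U$ be an affine scheme of finite type over a field $L$. A subset $\Omega\subset U(L)$ is \emph{trapped} if every rational map $\P^1_L\dashrightarrow U$ which takes a value in $\Omega$ at some $L$-point is defined at all $L$-points and sends them into $\Omega$.
\end{defi}

\begin{lem}\label{spec}
Let $k$ be algebraically closed, $R=k[[t]]$ and $K=k((t))$. Let $X$ be a smooth projective geometrically integral $K$-variety of positive dimension. Let $\mathcal U$ be an affine $R$-scheme of finite type with $\mathcal U_K$ open in $X$. Suppose that, over some extension $L/k$, the special fibre has a trapped subset $\Omega$ containing a point where $\mathcal U/R$ is smooth. Then $X_{\bar K}$ is not retract rational.
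\end{lem}

\begin{proof}
Suppose that it is. After replacing $t$ by a root, $X$ is retract rational over $K$ and $X\setminus\mathcal U_K$ has a $K$-point. In characteristic zero, any two points of a smooth projective retract rational variety over any extension field are $R$-equivalent \cite[\S8]{KS}.

Let $\tilde\Omega\subset\mathcal U(L[[t]])$ be the set of points reducing into $\Omega$. It is a proper subset of $X(L((t)))$, and it is nonempty by Hensel's lemma. Hence there is a morphism $\gamma:\P^1\to X$ over $L((t))$ with $\gamma(0)\in\tilde\Omega$ and $\gamma(\infty)\notin\tilde\Omega$.

Choose a projective $R$-scheme $\bar{\mathcal U}$ containing $\mathcal U$ as an open subscheme. Then $\gamma$ gives a rational map $\bar\gamma:\P^1_{L[[t]]}\dashrightarrow\bar{\mathcal U}$, which we resolve by blowing up closed points. The reduced geometric special fibre of the source is a tree of lines. The path in it between the sections $0$ and $\infty$ is fixed by the Galois group. It therefore consists of copies of $\P^1_L$ meeting in $L$-points. As $\Omega$ is trapped, $\bar\gamma(\infty)$ reduces into $\Omega$. So $\gamma(\infty)=\bar\gamma(\infty)\in\tilde\Omega$, a contradiction.
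\end{proof}

\begin{defi}
Let $U$ be an affine variety over a field $F$. A \emph{barrier} on $U$ assigns to each extension $K/F$ and each $P\in U(K)$ the isometry class of a Pfister form $\pi(P)$ over $K$, compatibly with field extensions. We require, for every extension $\kappa/F$ and every $P\in U(\kappa((\tau)))$:
\begin{itemize}
\item[(a)] if $P\in U(\kappa[[\tau]])$, then $\pi(P)\simeq\pi(P(0))_{\kappa((\tau))}$;
\item[(b)] otherwise $\pi(P)$ is hyperbolic.
\end{itemize}
\end{defi}

\begin{lem}\label{bar}
Given a barrier and an extension $L/F$, the set of $P\in U(L)$ with $\pi(P)$ anisotropic is trapped.
\end{lem}

\begin{proof}
A rational map $\P^1_L\dashrightarrow U$ is a point $P\in U(L(\P^1))$. By (a) and (b), all second residues of $\pi(P)$ vanish. By Milnor's exact sequence its Witt class comes from an element $\omega\in W(L)$. If the map takes a value in our set, then $\omega\neq0$ by (a). In that case $\pi(P)$ is not hyperbolic over the completion at any $L$-point. By (b) the map is defined there, and by (a) its value lies in our set.
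\end{proof}

The next lemma is due to Hoffmann and Izhboldin \cite{HI}. We recall a proof.

\begin{lem}\label{HI}
An anisotropic form representing $1$ becomes a subform of an anisotropic Pfister form over some purely transcendental extension.
\end{lem}

\begin{proof}
We use induction, starting from $\langle1\rangle$. Let $\varphi\perp\langle c\rangle$ be anisotropic, and let $\pi=\varphi\perp\psi$ be an anisotropic Pfister form. Put $h=c-\psi(\xi)$, with new variables $\xi$. Then $\pi\perp h\pi$ contains $\varphi\perp\langle c\rangle$. If it were isotropic, $\pi$ would represent $\psi(\xi)-c$. By the Cassels--Pfister subform theorem, $\pi$ would contain $\psi\perp\langle-c\rangle$. Then $\varphi$ would represent $-c$, which is false.
\end{proof}

\section{Cyclic covers and Hessians}

We first describe the degeneration. The weights below follow the idea of \cite[\S4]{BBPZ}.

Let $A\subset\A^n_\C$ be an affine open subset. Let $\mathbf f_1,\ldots,\mathbf f_r$ be tuples of regular functions on $A$, with $c$ functions in all, whose differentials are independent along their common zero locus $Z$. Suppose given polynomials $G_1,\ldots,G_r$ of degree $\leq d$, and quadratic forms $h_j$ with coefficients in $\mathcal O(A)$, such that
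\begin{equation}\label{chain}
G_j\equiv h_j(\mathbf f_j)\pmod{\mathbf f_1,\ldots,\mathbf f_{j-1}}.
\end{equation}
Put $q=(h_1\perp\cdots\perp h_r)|_Z$. Let $k\supset\C$ be an algebraically closed field of the same cardinality as $\C$, and let $g\in k[x_1,\ldots,x_n]$ have degree $\leq d$. Define
$$U:\quad y^m=q(W)+g\qquad\text{in } Z_k\times\A^{c+1}.$$

\begin{prop}\label{crit}
Let $Z\to S$ be a morphism to a non-uniruled complex variety. Let $F'$ be an extension of $\C$ containing $k$ and $\C(S)$, and let $U_\eta$ be the fibre of $U$ over the resulting point $\eta\in S(F')$. Suppose that $U_\eta$ has a barrier, which is anisotropic at some point where the equation has a nonzero derivative in $y$ or $W$. Then a very general cyclic cover of $\P^n_\C$ of degree $m$ and branch degree $d$ is not retract rational.
\end{prop}

\begin{proof}
Put $\lambda_j=3^{r-j}m$ and $e=2\lambda_1$. Take $G\in k[x]$ of degree $d$ with coefficients algebraically independent over the field generated over $\Q$ by those of $g$ and the $G_j$. Let $X$ be the cover over $K=k((t))$ with affine equation $y^m=f$, where
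$$f=\sum_j t^{e-2\lambda_j}G_j+t^eg+t^{e+1}G.$$
The coefficients of $f$ are algebraically independent over $\Q$, so $X$ is smooth.

Introduce variables by $\mathbf f_j=t^{\lambda_j}\mathbf W_j$. Since $\lambda_{j-1}>2\lambda_j$, formula \eqref{chain} gives $f=t^e(\sum h_j(\mathbf W_j)+g+th)$ for some $h\in(\mathcal O(A)\otimes_\C k[t])[W]$. Define $\mathcal U\subset A\times\A^{c+1}$ over $k[[t]]$ by
$$\mathbf f_j=t^{\lambda_j}\mathbf W_j,\qquad y^m=\sum h_j(\mathbf W_j)+g+th.$$
After multiplying $y$ by $t^{e/m}$, its generic fibre is the part of $X$ over $A$. Its special fibre is $U$. By the Jacobian criterion, $\mathcal U$ is smooth over $k[[t]]$ at the given point.

Let this point be defined over $L\supset F'$. A rational map $\P^1_L\dashrightarrow S_L$ through $\eta$ is constant: otherwise, spreading it out would show that $S$ is uniruled. So the trapped subset of $U_\eta(L)$ from Lemma \ref{bar} is trapped in $U(L)$. By Lemma \ref{spec}, $X_{\bar K}$ is not retract rational. Finally, the coefficients of $f$ can be sent to any complex numbers algebraically independent over $\Q$ by a field isomorphism $\bar K\simeq\C$.
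\end{proof}

Anisotropy will come from the following Noether--Lefschetz statement. Let $\phi:T\to T'$ be a morphism of degree $2$ between smooth projective complex varieties of dimension $2e$. Assume that $\phi$ is small: for $i>0$, fibres of dimension $i$ occur in codimension $>2i$. Let $T'\to\P^M$ be finite and birational onto its image.

A general quadratic form $Q$ on $\C^{M+1}$ defines smooth double covers $Y\to T$ and $Y'\to T'$, by $y^2=Q$. The part of $H^{2e}(Y,\Q)$ anti-invariant under $y\mapsto-y$ is a sum of Hodge structures $V^+\oplus V^-$. Here $V^+$ is pulled back from $Y'$, and $V^-$ is killed by push-forward to $Y'$.

\begin{lem}\label{NL}
Assume that each of $V^+$, $V^-$ has a nonzero $(2e,0)$-part or an indefinite intersection form. Then for very general $Q$, every algebraic class in $H^{2e}(Y,\Z)$ is pulled back from $H^{2e}(T,\Z)$. In particular, if $T$ is fibred over a variety $B$ of dimension $e$, then the generic fibre of $Y\to B$ has no closed point of odd degree.
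\end{lem}

\begin{proof}
Let $T^\circ\subset T$ be the locus $Q\neq0$. It has a proper small map to an affine variety. By Artin's vanishing theorem, $H^i_c(T^\circ,\mathcal F)=0$ for $i<2e$ and every local system $\mathcal F$ over a coefficient field of any characteristic.

This has two consequences. First, the cokernel of $H^{2e}(T,\Z)\to H^{2e}(Y,\Z)$ is torsion free. Indeed, it embeds in $H^{2e}_c(T^\circ,\Z^-)$, where $\Z^-$ is the sign local system. Second, the anti-invariant rational cohomology of $Y$ lies in degree $2e$. So it is primitive for a polarisation coming from $T$. By the Hodge--Riemann relations, neither $V^+$ nor $V^-$ consists of Hodge classes.

Next we show that the monodromy on $V^\pm$ is irreducible. The Radon transform is an equivalence on perverse sheaves modulo constant ones (Brylinski \cite{Br}; \cite[Ch.~IV]{KW}). Hence, if $\mathcal K$ is a simple perverse sheaf on a projective space, the local system $\Lambda\mapsto H^{-1}(\Lambda,\mathcal K|_\Lambda)$ on general hyperplanes has at most one nontrivial composition factor. By the Veronese embedding, the same holds for general quadrics.

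Let $o\in\P^{M+1}$ be the point where only $y$ is nonzero. The total space of $\mathcal O_T(1)$ maps to $\P^{M+1}\setminus\{o\}$ by a proper small map of degree $2$ onto its image. The direct image of $\Q[2e+1]$ is therefore a sum of two simple perverse sheaves $\mathcal K^\pm$, attached to the trivial and sign characters. Take their intermediate extensions across $o$.

The variety $Y$ is the preimage of the quadric $y^2=Q$. Every quadric avoiding $o$ takes this form on completing the square. So $V^\pm$ is a direct summand of the local system attached to $\mathcal K^\pm$. It has no trivial composition factor, since the loop $\exp(i\theta)Q$ acts on it by $-1$. Hence it is irreducible.

For very general $Q$, the Hodge classes in $V^\pm$ form a monodromy invariant subspace, which must be zero. An integral algebraic class thus comes from $T$ rationally. It does so integrally because the cokernel is torsion free. A class from $T$ has even degree on the fibres of $Y\to B$, which gives the last assertion.
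\end{proof}

We now construct the quartic used in dimension $7$. Let $E\subset\P^5$ be an elliptic normal sextic, with $\mathcal L=\mathcal O_E(1)$ and normal bundle $N$. It is projectively normal, and its ideal is generated by nine quadrics $R_1,\ldots,R_9$. Projection from the tangent line at $p\in E$ embeds $E$, by $\mathcal L(-2p)$, as a quartic curve $E_p\subset\P(N_p)=\P^3$.

Choose distinct square roots $\mathcal M_1,\mathcal M_2$ of $\mathcal L$. Let $C_i$ be the determinant of the symmetric $3\times3$ matrix of linear forms given by $\Sym^2H^0(\mathcal M_i)\to H^0(\mathcal L)$. For a very general quadratic form $Q$, put
\begin{equation}\label{G7}
G=Q(R_1,\ldots,R_9)+w_1C_1+w_2C_2.
\end{equation}
The matrices have rank one on $E$, so this quartic in $\P^7$ is singular along the cone over $E$.

Let $F=\C(E)$, and let $p\in E(F)$ be the generic point, in the chart $x_0=1$. The quadratic part of $G$ at $(p,w)$ is a form $H_w=H_0+w_1H_1+w_2H_2$ on $N_p$. Put
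$$\varphi_w=y^2-H_w,\qquad D=\{\det H_w=0\}\subset\A^2_F,$$
and let $\Gamma\subset\P^4_F$ be defined by $y^2-H_0=H_1=H_2=0$.

\begin{lem}\label{ell}
\begin{itemize}
\item[(i)] $E_p$ is the complete intersection $H_1=H_2=0$, and $\nu:\Gamma\to E_p$ is a double cover with eight distinct branch points.
\item[(ii)] $D$ is smooth and geometrically integral, and $H_w$ has rank $3$ at all its points.
\item[(iii)] There is a quartic form $g(x,w)$ such that $g(p,w)=\det H_w$ up to a square in $F^*$.
\item[(iv)] $\Pic^1_\Gamma(F)=\emptyset$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $\sigma_1,\sigma_2$ be a basis of $H^0(\mathcal M_i(-p))$, and let $x_{ab}$ be the linear form $\sigma_a\sigma_b$. Then $H_i$ is a nonzero multiple of $x_{11}x_{22}-x_{12}^2$. This is a cone containing $E_p$ whose ruling cuts out $|\mathcal M_i(-p)|$. The two cones are distinct, so they cut out $E_p$. The differentials $d_pR_i$ span $N_p^*$. Hence at each point of $E$, the form $H_0=Q(d_pR)$ runs through all quadratic forms as $Q$ varies. This gives (i).

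(ii) For the same reason, $H_0+\langle H_1,H_2\rangle$ is a general translate of a plane in the space of forms. It is therefore transverse to the rank strata. The closure of $D$ meets the line at infinity in four distinct points, the four cones through $E_p$. So it is a smooth plane quartic.

(iii) The form $H_0$ is a section of $\Sym^2N^*\otimes\mathcal L^4$, and $H_1,H_2$ are sections of $\Sym^2N^*\otimes\mathcal L^3$. Since $\det N\simeq\mathcal L^6$, the coefficient of $w_1^iw_2^j$ in $\det H_w$ is a section of $\mathcal L^{4-i-j}$. It lifts by projective normality. Changing the trivialisation of $\det N$ multiplies the determinant by a square.

(iv) Let $T=E\times E$. The symmetric bilinear forms $d_aR_i(b)$ generate the line bundle $\mathcal M=(\mathcal L\boxtimes\mathcal L)(-2\Delta)$. They define a morphism $T\to\P^8$ which factors through $T'=\Sym^2E$. We have $(\mathcal M^2)=72-48=24$, so $\mathcal M$ is ample. The image spans $\P^8$, hence has degree at least $7$. The morphism has even degree onto its image, so this degree is $2$.

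We are in the situation of Lemma \ref{NL}. The $(2,0)$-part of $V^+\oplus V^-$ is $H^0(T,K_T\otimes\mathcal M)$, of dimension $12$. The symmetric sections of $\mathcal M$ are the quadrics through $E$, so they form a subspace of dimension $9$. Thus both $V^+$ and $V^-$ have a nonzero $(2,0)$-part. The generic fibre of $Y\to E$ is $\Gamma$, so $\Gamma$ has no divisor of odd degree. As $\operatorname{Br}F=0$, this proves (iv).
\end{proof}

\begin{lem}\label{field}
There is an extension $F'/F$ such that:
\begin{itemize}
\item[(i)] $\varphi_w$ is anisotropic over $F'(w_1,w_2)$;
\item[(ii)] for every $\kappa/F'$ and $w\in D(\kappa)$, the form $\varphi_w$ has a zero outside its radical.
\end{itemize}
\end{lem}

\begin{proof}
Let $J$ be the Jacobian of $\Gamma$ and $\sigma$ the involution of $\nu$. Put $\Theta=\Pic^1_\Gamma/\nu^*\Pic^0_{E_p}$, a torsor under an abelian variety.

1. \emph{An endomorphism $\psi$ of $J$ which kills $\nu^*\Pic^0_{E_p}$ is an integer multiple of $1-\sigma$.}
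As the point of $E$ and $Q$ vary, the branch divisor fills a dense subset of $\Sym^8E$. So we may argue on a complex double cover of $E$ with eight very general branch points. There $\psi$ commutes with a subgroup of finite index of the monodromy group.

Triangulate $E$ with these points as vertices. The preimage of an edge is a closed curve $\delta$, and these curves span the anti-invariant part of $H_1(\Gamma,\Q)$. A nonzero power of the transvection in $\delta$ commutes with $\psi$, so $\delta$ is an eigenvector of $\psi$. Two edges of a triangle give curves with intersection number $\pm1$, so their eigenvalues agree. Hence $\psi$ is a rational multiple of $1-\sigma$.

It remains to see that $1-\sigma$ is indivisible. It sends the primitive class $\delta$ to $2\delta$. Modulo $2$ it equals $\nu^*\nu_*$, which is nonzero: as $\nu$ is ramified, $\nu_*$ is surjective and its transpose $\nu^*$ is injective.

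2. \emph{$\Pic^1_\Gamma$ has no $F(\Theta)$-point.}
Such a point extends to a morphism $\Theta\to\Pic^1_\Gamma$. Let $\psi$ be the linear part of the composite $\Pic^1_\Gamma\to\Theta\to\Pic^1_\Gamma$. Then $\psi$ fixes the class of $\Pic^1_\Gamma$ in $H^1(F,J)$. So does $\sigma$, since it acts on $\Pic^1_\Gamma$. By step 1 the class is zero, contradicting Lemma \ref{ell}(iv).

3. \emph{Construction of $F'$.}
For $w\in D$, the quadric $\varphi_w=0$ in $\P^4$ has rank $4$. The pairs $(w,\Lambda)$, with $\Lambda$ a plane on this quadric, form a smooth conic bundle $\Sigma^\circ\to\tilde D$. Here $\tilde D\to D$ is the discriminant double cover. It is obtained by taking the square root of a general principal $3\times3$ minor of $H_w$. This minor has poles of order $3$ at infinity, so $\tilde D$ is geometrically integral.

Each $\Lambda$ projects isomorphically to a plane in $\P^3$, and $\Lambda\cap\Gamma$ is defined in $\Lambda$ by $H_1=H_2=0$. So $\Lambda\cap\Gamma$ is a divisor of degree $4$, whose image under $\nu_*$ is a plane section of $E_p$. Let $\Sigma$ be a smooth projective compactification of $\Sigma^\circ$ on which the map to $\Sym^4\Gamma$ is a morphism.

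The universal divisor induces a homomorphism of Picard schemes $\Pic_\Gamma\to\Pic_\Sigma$. It sends $\Pic^1_\Gamma$ to classes of degree one on the conics, since a general point of $\Gamma$ lies on exactly one plane of each ruling. It kills $\nu^*\Pic^0_{E_p}$, since $\Sigma\to\Sym^4E_p$ factors through a projective space. We obtain a morphism $\Theta\to\Pic_\Sigma$, hence an $F(\Theta)$-point of $\Pic_\Sigma$. The obstruction to representing this point by a line bundle lies in $\operatorname{Br}F(\Theta)$. Let $F'$ be the function field of a Severi--Brauer variety with this class.

4. Over $F'(\tilde D)$ the generic conic has a line bundle of degree one, so it splits. Thus the nondegenerate part of $\varphi_w$ over $F'(D)$, which has rank $4$, is isotropic over its discriminant extension. It is therefore isotropic over $F'(D)$. The resulting rational section of the quadric surface bundle extends over the smooth curve $D_{F'}$. This gives (ii).

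A rational map from a Severi--Brauer variety to $\Pic^1_\Gamma$ is constant. So $\Pic^1_\Gamma(F')=\emptyset$ by step 2. By Colliot-Th\'el\`ene and Levine \cite{CTL}, if the generic member of a net of quadrics in $\P^4$ has a rational point, then the base curve has a zero-cycle of degree one. This gives (i).
\end{proof}

The last two lemmas are used in dimension $\geq15$. For a quadratic form $Q$ on $\bigwedge^2\C^{N+1}$ and $z=(1,z_1,\ldots,z_N)$, let $H_z$ denote the form $\mathbf e\mapsto Q(z\wedge\mathbf e)$ on vectors $\mathbf e=(0,e_1,\ldots,e_N)$.

\begin{lem}\label{GM}
Let $N\geq4$, and let $B\subset\P^N$ be a smooth quadric with generic point $z$. For very general $Q$, the form $\langle1\rangle\perp H_z$ is anisotropic over $\C(B)$.
\end{lem}

\begin{proof}
Let $T$ be the variety of pairs consisting of a point of $B$ and a line of $\P^N$ through it. Let $T'=\mathrm{Gr}(2,N+1)$, in its Pl\"ucker embedding. Both have dimension $2N-2$, and $T\to T'$ has degree $2$. It is finite except over the lines contained in $B$. These have codimension $3$ and give fibres $\P^1$, so the map is small. The generic fibre of $Y\to B$ is the quadric $y^2=H_z$. By Lemma \ref{NL}, it suffices to show that $V^+$ and $V^-$ are indefinite.

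Take a standard chart of $2\times(N-1)$ matrices $(x_{ij})$ on $T'$, centred at a point over which $T\to T'$ is \'etale. In this chart, the polynomial
$$Q_0=(x_{12}-x_{21})^2+(x_{13}-x_{22})^2+\sum_{j\geq4}(x_{1j}^2+x_{2j}^2)+C$$
is a quadric in the Pl\"ucker coordinates. Here $C$ is a general combination, with linear coefficients, of the $2\times2$ minors of the first three columns. On the kernel of the quadratic part, $C$ defines a general cubic surface through a twisted cubic, which is smooth.

So $y^2-Q_0$ is semi-quasihomogeneous at the origin. Its Milnor lattice is that of a sum of four cubes and $2N-5$ squares. By Brieskorn's formula \cite{Bk}, the two indices of inertia count the $j\in\{1,2\}^4$ according to the parity of $\lfloor\frac12+\frac13\sum j_i\rfloor$. They are $14$ and $2$, so the lattice is indefinite.

For general $Q$ near $Q_0$, the Milnor fibre embeds in $Y'$ and lifts to two disjoint copies in $Y$. Its middle homology is anti-invariant, because it is a double cover of a ball. Each cycle on it has two lifts $\delta_1,\delta_2$, and $\delta_1\pm\delta_2\in V^\pm$. On these classes the intersection form is twice the Milnor form.
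\end{proof}

Let $l\geq2$ and $N=l+2$. On $\A^{3l+4}$ take coordinates
$$u,\quad a_0,\ldots,a_l,\quad b_0,\ldots,b_l,\quad r_1,\ldots,r_{l+1},$$
and put $z=(z_0,\ldots,z_N)=(1,u,a_0,\ldots,a_l)$.

\begin{lem}\label{tor}
There are polynomials $f_j,G_j$ for $1\leq j\leq2l+3$, an ordering $(c_j)$ of $1,a_0,\ldots,a_l,b_0,\ldots,b_l$, and a quadratic form $Q$, such that:
\begin{itemize}
\item[(i)] $G_j\equiv c_jf_j^2\pmod{f_1,\ldots,f_{j-1}}$, and $G_j=\sum_iz_iC_{ij}$ with $\deg C_{ij}\leq3$;
\item[(ii)] in the open set $ua_0\cdots a_l\neq0$, the $f_j$ have independent differentials along their zero locus $S$, which is irreducible and not uniruled;
\item[(iii)] the forms $q_0=\langle1\rangle\perp H_z$ and $q_1=\langle u,c_1,\ldots,c_{2l+3}\rangle$ are anisotropic over $\C(S)$.
\end{itemize}
\end{lem}

\begin{proof}
We use the first row of the table, then the second and third rows for each $i=1,\ldots,l$ in turn, then the fourth row.
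$$\begin{array}{l|l|l}
f&c&G\\ \hline
a_0b_0-u&1&(a_0b_0-u)^2\\
r_i-a_{i-1}a_i&b_{i-1}&b_{i-1}r_i^2-2ua_ir_i+ua_{i-1}a_i^2\\
a_ib_i-u&a_{i-1}&r_ia_ib_i^2-2ur_ib_i+u^2a_{i-1}\\
r_{l+1}-b_{l-1}a_l&b_l&b_lr_{l+1}^2-2ub_{l-1}r_{l+1}+ua_lb_{l-1}^2
\end{array}$$
In the open set of (ii), these equations define a torus with coordinates $u,a_0,\ldots,a_l$. For the last step take $c=a_l$ and
$$f=\Lambda+u(h+\gamma a_l),\qquad h=\alpha a_{l-1}+\beta b_{l-1}.$$
Here $\Lambda$ is a polynomial of degree $\leq1$ in all the coordinates, and $(\Lambda,\alpha,\beta,\gamma)$ is very general. Put
$$G=a_l\Lambda^2+2ua_l\Lambda(h+\gamma a_l)+u^2(\alpha r_l+\beta r_{l+1})(h+2\gamma a_l)+\gamma^2ua_lr_lr_{l+1}.$$

(i) Expand $cf^2$ and substitute the earlier relations. In the last step, use $a_lh\equiv\alpha r_l+\beta r_{l+1}$ and $r_lr_{l+1}\equiv ua_l^2$. Each $G_j$ has degree $\leq4$, and each of its quartic monomials is divisible by $u$ or by some $a_i$.

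(ii) On the torus, $f$ is a general combination of a set of monomials. This set includes all $a_i$ and $u/a_i$, as well as $ua_{l-1}$ and $u^2/a_{l-1}$. The exponents of the $a_i$ and $u/a_i$ span a polytope of codimension one, centred at the exponent of $u^{1/2}$. The midpoint of the last two is the exponent of $u^{3/2}$, which is not in the affine span of that polytope. So the exponent of $u$ is interior to the Newton polytope of $f$. By Khovanskii \cite{Kh}, $S$ is smooth and irreducible, and its geometric genus is the number of interior lattice points. This is positive, so $S$ is not uniruled.

(iii) A nontrivial zero over the geometric generic member of this family of hypersurfaces specialises to one over any integral member. So it suffices to find, for each form, one integral member over which it is anisotropic. For $q_0$ take $f=1+a_0+r_1+\cdots+r_l+ua_l$. This is the smooth quadric
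$$z_0^2+z_0a_0+a_0a_1+\cdots+a_{l-1}a_l+a_lu=0,$$
and Lemma \ref{GM} applies. For $q_1\simeq\langle1,u\rangle\otimes\langle1,a_0,\ldots,a_l\rangle$ take $f=r_1-a_2$. Then $a_2=a_0a_1$, and the entries become distinct squarefree monomials in independent variables.
\end{proof}

\section{Covers that are not retract rational}

\begin{theo}\label{main}
Let $X$ be a cyclic cover of $\P^n_\C$ of degree $m\geq 2$, branched along a very general hypersurface of degree $d\geq4$. Assume either that $n\geq15$, or that $n=7$ and $(m,d)\neq(4,4)$. Then $X$ is not retract rational.
\end{theo}

\begin{proof}
We apply Proposition \ref{crit} in three cases, which together cover the statement.

\medskip\noindent
{\bf Case 1: $m=2$ and $n=7$.}
Take $k=\C$, the quartic $G$ of \eqref{G7}, and the quartic $g$ of Lemma \ref{ell}(iii), in the chart $x_0=1$. Let $A'\subset\A^5$ be an affine open subset meeting $E$, in which the ideal of $E$ has four generators. These form $\mathbf f_1$. Put $A=(A'\times\A^2)\setminus\{g=0\}$ and $S=E$. Since $G$ is singular along the smooth variety $Z$, it is a quadratic form in $\mathbf f_1$. Over the field $F'$ of Lemma \ref{field}, we have
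$$U_\eta=\{(w,\xi)\in\A^2\times\A^5:\ \varphi_w(\xi)=g(p,w)\neq0\}.$$

At a point $P=(w,\xi)$, the five-dimensional form $\varphi_w$ represents its determinant $\delta$. Hence $\varphi_w\simeq\langle\delta\rangle\perp\lambda\pf{a,b}$ for some $\lambda,a,b$. So $\varphi_w$ is a neighbour of
$$\pi(P)=\pf{a,b,\lambda\delta}.$$
This Pfister form depends only on $\varphi_w$. It is hyperbolic exactly when $\varphi_w$ is isotropic.

We check that $\pi$ is a barrier. If $P\in U_\eta(\kappa[[\tau]])$, then $\varphi_w$ is unimodular, hence isometric to its reduction. This gives (a). If $P\in U_\eta(\kappa((\tau)))$ is not in $U_\eta(\kappa[[\tau]])$, there are three possibilities.
\begin{enumerate}
\item $w$ has a pole. Then a multiple of $H_w$ reduces to a nonzero member of the pencil $\langle H_1,H_2\rangle$. Any $F$-point of $E_p$ is a smooth zero of this member.
\item $w$ is integral and $w(0)\in D$. Then the reduction of $\varphi_w$ has a smooth zero, by Lemma \ref{field}(ii).
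\item $w$ is integral, $w(0)\notin D$, and $\xi$ has a pole. Then the leading coefficient of $\xi$ is a zero of the nondegenerate reduction.
\end{enumerate}
In each case $\varphi_w$ is isotropic by Hensel's lemma. This gives (b).

It remains to show that $\varphi_w$ is anisotropic at the generic point of $U_\eta$. By Lemma \ref{field}(i), it is anisotropic over $F'(w)$. If it represents $\delta$ over $F'(w)$, then $F'(U_\eta)/F'(w)$ is purely transcendental and we are done. Otherwise $\varphi_w$ is not a Pfister neighbour. By Hoffmann \cite{Ho}, an anisotropic five-dimensional form which is not a Pfister neighbour stays anisotropic over the function field of any form of dimension $\geq6$. We apply this to the Albert form $\varphi_w\perp\langle-\delta\rangle$, whose function field is $F'(U_\eta)$.

\medskip\noindent
{\bf Case 2: $m$ even and $n\geq15$.}
Write $n=4l+7+\iota$, with $l\geq2$ and $0\leq\iota\leq3$. We use the coordinates of Lemma \ref{tor}, together with $v=(v_0,\ldots,v_N)$. If $\iota>0$, we add a coordinate $w$ and the first $\iota-1$ of two coordinates $\xi_1,\xi_2$. Put $s=v_0$ and $\mathbf e=v-sz$. Let $A$ be the open set where $u$, all $a_i$, $s$ and (if present) $w$ are nonzero.

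The first tuple is $(e_1,\ldots,e_N)$, with the quartic $Q(z\wedge v)=H_z(\mathbf e)$. Then come the $f_j$, with the polynomials $\sum_iv_iC_{ij}$. These have degree $\leq4$ and are congruent to $sG_j$ modulo $\mathbf e$. Last come $\xi_1,\xi_2$, if present, with the quartics $uw\xi_1^2$ and $v_1w\xi_2^2$. Thus $Z$ is the product of $S$ and the torus with coordinates $s$ or $(s,w)$. The form $q$ is $H_z\perp s\langle c_1,\ldots,c_{2l+3}\rangle$, with further entries $uw$ and $usw$ for $\xi_1$ and $\xi_2$.

For a field $M$, let $M\{\epsilon\}$ be the field of Puiseux series over $M$. Take $k=\C\{\epsilon\}$, and fix a nonzero constant vector $\mathbf e^0$ with zeroth entry $0$. Put $g=g_0+\epsilon g_1$, where
$$\begin{array}{lll}
g_0=Q(v\wedge\mathbf e^0),&g_1=v_1(1-s)^2&\text{if }\iota=0,\\[2pt]
g_0=sw^2,&g_1=us^3+sw^3+w&\text{if }\iota>0.
\end{array}$$
For $\iota=0$, these restrict on $Z$ to $s^2H_z(\mathbf e^0)$ and $us(1-s)^2$. In both cases $q$ represents $g_0|_Z$.

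Consider the form
$$\Phi(s,w)=q_0\perp sq_1\perp w\langle1,u\rangle\perp sw\langle1,u\rangle.$$
If $\iota=0$, we omit everything involving $w$ or $\mu$, here and below. By Lemma \ref{tor}(iii) and Springer's theorem, $\Phi(\lambda,\mu)$ is anisotropic over $\C(S)(\lambda,\mu)$, where $\lambda,\mu$ are new variables. By Lemma \ref{HI}, it lies in an anisotropic Pfister form $\pi_0$ over an extension $M$. Let $F'=M\{\epsilon\}$. For a point $P$ of $U_\eta$, put
$$\pi(P)=\pi_0\otimes\pf{\lambda s,\mu w}.$$
This form contains $\Phi(s,w)$. Condition (a) holds because $s$ and $w$ are units on $U_\eta$.

To prove (b), suppose that $\pi(P)$ is anisotropic over $\kappa((\tau))$. Diagonalise $H_z$ over $\C(S)$. In the equation
$$y^m-q(W)-\epsilon g_1=g_0,$$
the terms on the left are distinct diagonal entries of $\Phi(s,w)$, multiplied by squares. Here $g_1$ counts as one term if $\iota=0$, and as three terms otherwise. Since $\Phi(s,w)$ is anisotropic, Hensel's lemma shows that the terms of least valuation do not cancel. So every term has valuation at least that of $g_0$.

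For $\iota=0$, this shows that $(1-s)^2/s$ is integral, so $s$ is a unit. For $\iota>0$, it shows that $s^2/w^2$, $w$ and $1/(sw)$ are integral, so $s$ and $w$ are units. Then $g_0$ is a unit, and therefore $y$ and $W$ are integral. This proves (b).

Finally, let $s,w$ be variables and $L=M(s,w)\{\epsilon\}$. The quotient $g/g_0$ is a square in $L$. So $U_\eta$ has an $L$-point $P$ with these coordinates $s,w$, with $y=0$ and $q(W)=-g\neq0$. By Springer's theorem, $\pi(P)$ is anisotropic.

\medskip\noindent
{\bf Case 3: $m\geq3$, $d\geq5$ and $n\geq5$.}
Write $n=2c-1$ or $n=2c$, with $c\geq3$. Let $S\subset\A^{2c-1}$ be defined by $c$ general quadrics $f_1,\ldots,f_c$. Its projective closure is smooth with trivial canonical bundle, so $S$ is not uniruled. Take $k=\C$, $A=\A^n$, $g=1$ and
$$G_1=f_1^2+x_1f_2^2+\cdots+x_{c-1}f_c^2.$$
If $n=2c$, add $f_{c+1}=x_n$ to the tuple and $x_1x_2x_n^2$ to $G_1$. Then $Z=S$, the form $q$ is contained in $\pi_0=\pf{x_1,\ldots,x_{c-1}}$, and $U_\eta$ is given by $y^m-1=q(W)$.

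Factor $y^m-1=\rho\rho'$, with $\rho$ monic of degree $2$. Put $\pi(P)=\pi_0\otimes\pf{\rho(y)}$ if $\rho(y)\neq0$, and $\pi(P)=\pi_0\otimes\pf{\rho'(y)}$ if $\rho'(y)\neq0$. When both apply they agree, since $\rho\rho'$ is then a value of $\pi_0$. At an integral point one of $\rho,\rho'$ is a unit, which gives (a). If $y$ has a pole, then $\rho(y)$ is a square. If $y$ is integral and $W$ has a pole, then $q$ is isotropic. This gives (b).

Let $C$ be the curve $W_1^2=y^m-1$. As $m\geq3$, the function $\rho$ is not a square on $C$. Setting the other $W_i$ equal to zero gives a point $P$ over $\C(S\times C)$. The functions $x_1,\ldots,x_{c-1}$ are local parameters at some point of $S$. So this field embeds in $\C(C)((x_1))\cdots((x_{c-1}))$, where $\pi(P)$ is anisotropic by Springer's theorem.
\end{proof}

{\it Remark.} The proof finds two points that are not $R$-equivalent over an extension of the ground field. Unlike \cite{CTP}, it does not show that these covers fail to be universally $CH_0$-trivial, and it does not produce examples over number fields.

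\medskip
{\bf Examples.}
\begin{enumerate}
\item Taking $m=2$, $d=4$, $n=7$ shows that a very general quartic double sevenfold is not stably rational. This is a Fano variety of index $6$.
\item Taking $m=2$, $d=4$, $n\geq15$ gives Fano varieties of index $n-1$ that are not stably rational.
\item For $n\geq15$, the quartic hypersurface $y^4=f(x_0,\ldots,x_n)$ with $f$ very general is not stably rational.
\end{enumerate}

\end{document}
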